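\documentclass{amsart}
\usepackage{amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[The rectified $n$-harmonic map flow]{The rectified $n$-harmonic map flow: gradient regularity and a singular circle at the endpoint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hong's rectified $n$-harmonic map flow on a closed $n$-manifold depends on a parameter $a\in[0,1]$ and is the usual $n$-harmonic map flow when $a=0$. For every $a\in(0,1]$ we construct a global solution whose gradient is H\"older continuous away from finitely many points, which answers a question of Hong. We then show that finiteness of the singular set fails at $a=0$. For $n\geq 40$ there is a smooth, almost round metric on $S^n$ for which an $n$-harmonic map flow into the round sphere blows up in finite time along a whole circle.
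\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\geq3$, and let $N\subset\R^L$ be a closed submanifold with second fundamental form $A$. The critical points $u:M\to N$ of the conformally invariant functional
\[E_n(u;M)=\frac1n\int_M|\nabla u|^n\,dv\]
are called $n$-harmonic maps.

On surfaces, Struwe \cite{St} showed that the heat flow of Eells and Sampson \cite{ES} has a global weak solution with finitely many singular points. Hungerb\"uhler \cite{Hu} studied the $n$-dimensional analogue
\begin{equation}\label{nflow}
\partial_tu=\dv(|\nabla u|^{n-2}\nabla u)+|\nabla u|^{n-2}A(u)(\nabla u,\nabla u).
\end{equation}
He obtained a global weak solution that is $C^{1,\alpha}$ outside closed sets $\Sigma_k\times\{T_k\}$, for finitely many times $T_k$. Singularities do occur, by Chen, Cheung, Choi and Law \cite{CCCL} and by Cheung and Hong \cite{CH}. Whether the sets $\Sigma_k$ must be finite is stated as an open problem in \cite{Ho} and \cite{CH}. Misawa \cite{Mi} has reported finiteness when the domain is flat $\R^n$.

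To get around this problem, Hong \cite{Ho} introduced the rectified flow
\begin{equation}\label{rflow}
(1-a+a|\nabla u|^{n-2})\,\partial_tu=\dv(|\nabla u|^{n-2}\nabla u)+|\nabla u|^{n-2}A(u)(\nabla u,\nabla u),
\end{equation}
where $a\in[0,1]$. For $a>0$, his main theorem gives a global weak solution such that, away from finitely many points, $u$ is H\"older continuous and $\nabla u$ is locally bounded. He asked whether the solution is $C^{1,\alpha}$. Our first result provides this regularity.

\begin{thm}\label{T1}
Let $a\in(0,1]$ and $u_0\in W^{1,n}(M,N)$. There are a global weak solution $u\in C([0,\infty);L^n)$ of \eqref{rflow} with $u(0)=u_0$ and non-increasing energy, and a set $\Sigma\subset M\times(0,\infty)$ of at most $C(M,N)E_n(u_0;M)$ points, such that
\[u,\ \nabla u\in C^{0,\alpha}_{loc}\big(M\times(0,\infty)\setminus\Sigma\big).\]
The exponent $\alpha>0$ depends only on $n$ and $L$. Outside $\Sigma$, the map $u$ is smooth wherever $\nabla u\neq0$.
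\end{thm}

When $a=1$, the left-hand side of \eqref{rflow} is understood to be zero where $\nabla u=0$.

For $a=0$ the gradient estimate goes back to DiBenedetto and Friedman \cite{DF}. For $a>0$ the system is not in divergence form. Scalar equations of this kind were treated by Jin and Silvestre \cite{JS} and by Imbert, Jin and Silvestre \cite{IJS}. As in these papers, we distinguish a degenerate and a non-degenerate alternative, and as in \cite{JS,IJS} we handle the first with the Krylov--Safonov theory. The scalar treatment of the second rests on the comparison principle, which we do not have. Its replacement is the identity \eqref{renorm}, which controls $\partial_tu$ on the set where the equation degenerates.

Secondly, we show that Theorem \ref{T1} cannot be extended to $a=0$. Thus the finiteness problem for \eqref{nflow} on closed manifolds has a negative answer.

\begin{thm}\label{T2}
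Let $n\geq40$. In every $C^\infty$-neighbourhood of the round metric on $S^n$ there is a metric $g$ with the following property. There are a smooth map $u_0$ of degree one from $(S^n,g)$ to the round sphere $S^n$, an embedded circle $\Gamma\subset S^n$ and a time $T<\infty$ such that the solution of \eqref{nflow} with initial value $u_0$ is regular on $S^n\times(0,T]\setminus(\Gamma\times\{T\})$, and
\[\limsup_{t\nearrow T}E_n(u(t);B_R(x))\geq E_n(\mathrm{id};S^n)\qquad\text{for all }x\in\Gamma,\ R>0.\]
\end{thm}

Here regular means that $u$ and $\nabla u$ are locally H\"older continuous, and $\mathrm{id}$ is the identity of the round sphere.

The solution consists of one bubble, which shrinks while it runs along a spiral of infinite length. The metric is chosen so that the energy of a bubble, as a function of its centre and scale, has a valley along the spiral. A Pohozaev identity shows that the bubble descends this valley in finite time. The main difficulty is that the energy released earlier is much larger than the present height of the walls of the valley. We use weighted energy inequalities to show that this energy is left behind.

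Two ideas in the construction have precedents. Brendle \cite{Br} used polynomial perturbations of the round metric to create a local minimum of a reduced energy for the Yamabe problem in high dimensions. Topping \cite{To} constructed harmonic map flows with winding behaviour, where the winding takes place in the target.

\begin{rem}
Our example uses the curvature of a smooth, non-analytic metric, so it says nothing about the flat case of \cite{Mi}. We leave the finiteness problem for \eqref{nflow} open when $3\leq n\leq39$.
\end{rem}

Section 2 contains the basic estimates for an approximate flow, and Theorem \ref{T1} is proved in Section 3. We construct the metric in Section 4, derive estimates at a fixed time in Section 5, and prove Theorem \ref{T2} in Section 6.

\section{Some estimates for the approximate flow}

For $a\in[0,1]$ and $\varepsilon\in(0,1]$ put
\[w=(\varepsilon^2+|\nabla u|^2)^{1/2},\quad F=w^{n-2}\nabla u,\quad \rho(w)=1-a+aw^{n-2},\quad\kappa(w)=\frac{w^{n-2}}{\rho(w)},\]
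and consider
\begin{equation}\label{app}
\rho\,\partial_tu=\dv F+w^{n-2}A(u)(\nabla u,\nabla u).
\end{equation}
This system is strongly parabolic. For smooth initial data it has a unique smooth $N$-valued solution for a short time. By Schauder theory the solution continues as long as $u$ and $\nabla u$ stay bounded in a H\"older norm. Unless stated otherwise, constants do not depend on $a$ or $\varepsilon$.

Multiplying \eqref{app} by $\Phi\,\partial_tu$, where $\Phi=\Phi(x)$ is Lipschitz, gives
\begin{equation}\label{energy}
\frac1n\frac d{dt}\int\Phi w^n+\int\Phi\rho|\partial_tu|^2=-\int\langle F\cdot\nabla\Phi,\partial_tu\rangle .
\end{equation}
If $a>0$, then $|F|^2\leq\rho w^n/a$, and hence
\begin{equation}\label{local}
\frac d{dt}\int\phi^2w^n\leq\frac na\int|\nabla\phi|^2w^n .
\end{equation}

The next estimate is a variant of one in \cite{Hu,CH}.

\begin{lem}\label{second}
We have $w^{n-2}|\nabla^2u|\leq|\nabla F|\leq Cw^{n-2}|\nabla^2u|$. For a cut-off function $\eta$ and any smooth field $F_0$,
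\[\int\eta^2|\nabla F|^2\leq C\int\eta^2\big(|\dv F|^2+|\nabla F_0|^2\big)+C\int(\eta^2+|\nabla\eta|^2)|F-F_0|^2.\]
\end{lem}
\begin{proof}
Since $\nabla_iF_j=w^{n-2}(\nabla_{ij}u+(n-2)w^{-1}\nabla_iw\nabla_ju)$, we have
\[\langle\nabla_iF_j,\nabla_jF_i\rangle=w^{2n-4}\Big(|\nabla^2u|^2+2(n-2)|\nabla w|^2+\frac{(n-2)^2}{w^2}|\nabla_iw\nabla_iu|^2\Big).\]
The first claim follows, and this expression is at least $c|\nabla F|^2$. For $Y=F-F_0$, two integrations by parts give
\[\int\eta^2\langle\nabla_iY_j,\nabla_jY_i\rangle\leq\int\eta^2|\dv Y|^2+C\int\big(\eta|\nabla\eta||Y||\nabla Y|+\eta^2|Y|^2\big).\]
Now apply Young's inequality.
\end{proof}

\begin{lem}\label{bochner}
Let $\cL=\partial_t-\kappa\big(g^{ij}+(n-2)w^{-2}\langle\nabla^iu,\nabla^ju\rangle\big)\nabla_{ij}$. There is $\beta=\beta(n)\geq2$ such that
\[\cL w^\beta\leq\beta\kappa w^{\beta-2}\big(-\tfrac12|\nabla^2u|^2+|\mathrm{Ric}|w^2+|A|^2w^4\big).\]
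\end{lem}
\begin{proof}
Write \eqref{app} as
\[\partial_tu=\kappa\big(\Delta u+(n-2)w^{-1}\nabla_jw\nabla_ju+A(\nabla u,\nabla u)\big),\]
differentiate, and multiply by $\nabla u$. The normal term contributes $\kappa|A(\nabla u,\nabla u)|^2$. As $0\leq w\kappa'\leq(n-2)\kappa$, the terms containing $\kappa'$ are bounded by $C\kappa|\nabla w||\nabla^2u|$. Therefore
\[w\cL w\leq\kappa\big(-\tfrac12|\nabla^2u|^2+C(n)|\nabla w|^2+|\mathrm{Ric}|w^2+|A|^2w^4\big).\]
Finally, $\cL w^\beta\leq\beta w^{\beta-2}(w\cL w-(\beta-1)\kappa|\nabla w|^2)$.
\end{proof}

Let $P_r=B_r\times(-r^2,0]$. For $\delta\leq1$, a \emph{$\delta$-solution} is a smooth solution of \eqref{app} on $\overline{P_1}$, for some $a$, $\varepsilon$, metric and target in $\R^L$, such that
\[w\leq1,\qquad\tfrac12\leq(g_{ij})\leq2,\qquad|\partial g|+|\partial^2g|\leq\delta,\qquad|A|\leq\delta .\]
Here $\partial$ denotes the spatial coordinate derivative. If $w\leq\mu$ on the cylinder $B_r(x_0)\times(t_0-r^2/\kappa(\mu),t_0]$, then
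\begin{equation}\label{scale}
(\mu r)^{-1}u\big(x_0+rx,\ t_0+r^2t/\kappa(\mu)\big)
\end{equation}
solves \eqref{app} on $P_1$ with $w\leq1$. The new parameters are $a\mu^{n-2}/\rho(\mu)$ and $\varepsilon/\mu$, the metric is $g_{ij}(x_0+rx)$, and the target is $(\mu r)^{-1}N$.

\begin{lem}\label{time}
Let $u$ be a $1$-solution and $G=\sqrt\rho\,|\partial_tu|+|\nabla F|$. Then $\iint_{P_{3/4}}G^2\leq C$, and
\[|u(x,t)-u(x',t')|\leq C(|x-x'|+|t-t'|^{1/2})\quad\text{in }P_{3/4}.\]
\end{lem}
\begin{proof}
Since $|F|\leq w^{n-2}\leq\rho\leq1$, the first claim follows from \eqref{energy} and Lemma \ref{second}. For the second it suffices, by \eqref{scale}, to bound $|u(0,t)-u(0,-1)|$. For a unit vector $e\in\R^L$ let
\[h=(w^\beta+|x|^{2\beta})^{1/\beta},\qquad\Psi=\langle e,u\rangle+h-K|x|^2-K't .\]
For large $K$ we have $\Psi(x,t)<\Psi(0,t)$ when $|x|=1$. Suppose that $\Psi$ has its maximum at a point with $t>-1$. There $\nabla\Psi=0$ and $\cL\Psi\geq0$. In particular $|\nabla h|\leq w+CK|x|$, so $|\nabla h|^2/h\leq C_K$. We also have
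\[\cL h\leq\beta^{-1}h^{1-\beta}\cL h^\beta+C|\nabla h|^2/h,\qquad|\cL u|\leq C\kappa(|\nabla^2u|+1).\]
Lemma \ref{bochner} now gives
\[K'\leq C_K+\kappa|\nabla^2u|\big(C-\tfrac12h^{1-\beta}w^{\beta-2}|\nabla^2u|\big),\]
with $C$ independent of $K$.

If $w\geq|x|^2$, then $h^{1-\beta}w^{\beta-2}\geq\frac12$ and the last term is bounded above. If $w<|x|^2$, then $\nabla\Psi=0$ implies
\[h^{1-\beta}w^{\beta-1}|\nabla^2u|\geq(cK-C)|x|\geq(cK-C)w,\]
and the last term is non-positive for large $K$. In both cases a large $K'$ gives a contradiction. So the maximum is attained at $t=-1$, and $\langle e,u(0,t)-u(0,-1)\rangle\leq C$.
\end{proof}

\section{H\"older continuity of the gradient and global existence}

Fix a smooth function $\chi=\chi(w)\in[0,1]$ that equals $1$ for $w\leq\frac18$ and $0$ for $w\geq\frac14$. For a $1$-solution, let $\cB=\{w\leq\frac14\}$. Where $w\geq\frac18$ we have $|\partial_tu|+|\nabla^2u|\leq CG$. Since $w\,\partial_tw=\langle\nabla_ku,\nabla_k\partial_tu\rangle$, every smooth map $v$ satisfies
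\begin{equation}\label{renorm}
\begin{gathered}
\chi\,\partial_tv=\partial_t(\chi v)-\dv I+J,\\
|I|\leq C1_{\cB}|v|G,\qquad|J|\leq C1_{\cB}\big(|v|G^2+|\nabla v|G\big),
\end{gathered}
\end{equation}
where $I_k=\chi'w^{-1}\langle\nabla_ku,\partial_tu\rangle v$. The point is that $I$ and $J$ vanish where $w<\frac18$.

\begin{lem}\label{decay}
There are $\theta,\tau_0\in(0,\frac14)$ and $C$ with the following property. Let $\tau\leq\tau_0$ and let $u$ be a $\tau^2$-solution. Let $\ell=\ell(x)$ be affine, with $\frac12\leq(\varepsilon^2+|\nabla\ell|^2)^{1/2}\leq2$ at the origin and $\fint_{P_1}|u-\ell|^2\leq\tau^2$. Then some affine $\ell'(x)$ satisfies
\[\fint_{P_\theta}|u-\ell'|^2\leq\theta^3\tau^2,\qquad|\partial\ell'-\partial\ell|\leq C\tau .\]
\end{lem}
\begin{proof}
Let $v=u-\ell$, and let $w_0,F_0,\rho_0$ be the values of $w,F,\rho$ for $\ell$. Then $F_0$ has derivatives of order one and two bounded by $C\tau^2$. Also $|\nabla v|\geq\frac15$ on $\cB$. Both $\langle F-F_0,\nabla v\rangle$ and
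\[H=\tfrac1n(w^n-w_0^n)-\langle F_0,\nabla v\rangle\]
are comparable to $|\nabla v|^2$. Put $k=n+4$ and $m=\sup_{P_{3/4}}|v|$. By Lemma \ref{time}, $m^k\leq C\tau^2$.

\medskip\noindent{\bf Step 1.} We claim that
\begin{equation}\label{cacc}
\iint_{P_{1/2}}\big(G^2+|\nabla v|^2\big)\leq C\tau^2 .
\end{equation}
Let $\zeta$ be a cut-off function for $P_{1/2}$ in $P_{3/4}$. Since $\partial_tH=\langle F-F_0,\nabla\partial_tu\rangle$,
\begin{multline*}
\int\zeta^kH\Big|_{t=0}+\iint\zeta^k\rho|\partial_tu|^2\\
=\iint H\partial_t\zeta^k+\iint\big\langle\zeta^k\dv F_0-(F-F_0)\cdot\nabla\zeta^k,\partial_tu\big\rangle .
\end{multline*}
In the last integral write $\partial_tu=(1-\chi)\partial_tu+\chi\partial_tv$. The part containing $1-\chi$ and the term $\langle F\cdot\nabla\zeta^k,\chi\partial_tv\rangle$ are bounded pointwise by $C(\tau\zeta^k+\zeta^{k-1}|\nabla v|)G$. What remains is $\iint\langle\dv(\zeta^kF_0),\chi\partial_tv\rangle$. By \eqref{renorm} it is at most
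\begin{multline*}
Cm\int\zeta^{k-1}|\nabla v|^2\Big|_{t=0}\\
+C\iint\Big(\zeta^{k-2}|\nabla v|^2+\zeta^{k-1}|\nabla v|G+(m\zeta^{k-1}+m^2\zeta^{k-2})G^2\Big).
\end{multline*}
For any $\gamma>0$ we have $m\zeta^{k-1}+m^2\zeta^{k-2}\leq\gamma\zeta^k+C_\gamma m^k$. Using $\iint_{P_{3/4}}G^2\leq C$ and Lemma \ref{second}, and absorbing terms, we obtain
\[\iint\zeta^kG^2\leq C\iint\zeta^{k-2}|\nabla v|^2+C\tau^2 .\]
On the other hand, $|\dv(F-F_0)|\leq G+C\tau^2$. Testing with $\zeta^{k-2}v$ gives
\[\iint\zeta^{k-2}|\nabla v|^2\leq\gamma\iint\zeta^kG^2+C_\gamma\tau^2.\]
This proves \eqref{cacc}.

\medskip\noindent{\bf Step 2.} Consider any sequence of such solutions with $\tau\to0$. We may assume that $a$, $\varepsilon$, $g$ and $\partial\ell$ converge. On $P_{1/2}$ let $V=(1-\chi)v$. By \eqref{renorm} and \eqref{cacc},
\[\partial_tV=(1-\chi)\partial_tu-\dv I+J,\qquad\|I\|_{L^1}+\|J\|_{L^1}\leq C\tau^2.\]
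Moreover $V$, $\nabla V$ and $(1-\chi)\partial_tu$ are $O(\tau)$ in $L^2$, and $\|v-V\|_{L^2}\leq Cm\tau$. By the Aubin--Lions lemma \cite{Si}, along a subsequence $v/\tau\to\bar v$ strongly in $L^2(P_{1/2})$. Then $\nabla v/\tau\rightharpoonup\nabla\bar v$ and $(1-\chi)\partial_tu/\tau\rightharpoonup\partial_t\bar v$.

Considering $\cB$ and its complement separately, we find
\[|\rho\,\partial_tu-\rho_0(1-\chi)\partial_tu|\leq C|\nabla v|G,\qquad|F-F_0-F'(\nabla\ell)\nabla v|\leq C|\nabla v|^2 .\]
Hence $\rho_0\partial_t\bar v=\dv(F'(\nabla\ell)\nabla\bar v)$. This is a uniformly strongly parabolic system with constant coefficients. So $|\bar v-\bar\ell|\leq C\theta^2$ on $P_\theta$, for an affine $\bar\ell(x)$ with $|\partial\bar\ell|\leq C$, where $C$ is independent of the sequence. If $\theta$ was fixed with $C^2\theta<1$, then $\ell'=\ell+\tau\bar\ell$ works far enough along the subsequence. The lemma follows by contradiction.
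\end{proof}

\begin{lem}\label{nondeg}
There is $\eta>0$ such that every $\eta$-solution with $|\{w\leq1-\eta\}|\leq\eta$ satisfies $\osc_{P_r}\partial u\leq Cr^{1/2}$ for $r\leq1$.
\end{lem}
\begin{proof}
Take such solutions $u_j$ with $\eta_j\to0$. By Lemma \ref{time} we may assume that $u_j\to u$ uniformly on $P_{3/4}$, that $\varepsilon_j\to\varepsilon$, and that the metrics tend to a constant one. Also $w_j\to1$ in measure.

Apply \eqref{renorm} to $v=u_j-f$, where $f(x,t)$ is smooth. Since $|\cB|\to0$, all terms on the right tend to zero as distributions, except for a term of $L^1$-norm at most $C\|u_j-f\|_\infty$. As $f$ can be uniformly close to $u$, we get $\chi(w_j)\partial_tu_j\to0$ as distributions. Moreover
\[|\rho-(1-\chi)|\,|\partial_tu_j|\leq C(1-w_j)G\to0\quad\text{in }L^1.\]
Therefore $\partial_tu=\Delta u$. As $\dv F_j$ is bounded in $L^2$, for every test function $\phi$,
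\[\iint\phi\,w_j^{n-2}|\nabla u_j|^2=-\iint\langle u_j,\dv(\phi F_j)\rangle\to\iint\phi|\nabla u|^2 .\]
Thus $|\nabla u|^2=1-\varepsilon^2$, and $2|\nabla^2u|^2=(\Delta-\partial_t)|\nabla u|^2=0$. So $u$ is affine and independent of $t$.

Consequently, given $\tau>0$, if $\eta$ is small then the rescaling of a solution from $P_{1/4}(z)$ to $P_1$ satisfies the hypotheses of Lemma \ref{decay} for every $z\in P_{1/4}$, with $w_0$ close to $1$. We iterate that lemma with $\theta^{i/2}\tau$ in place of $\tau$. The slopes change by at most $C\theta^{i/2}\tau$ at step $i$, so the hypothesis on $\ell$ persists if $\tau$ is small. Hence the slope at scale $\theta^i$ is within $C\theta^{i/2}$ of $\partial u(z)$. Comparing the affine maps of neighbouring centres proves the claim.
\end{proof}

\begin{thm}\label{holder}
There are $\delta_0,\alpha,C>0$, depending only on $n$ and $L$, such that every $\delta_0$-solution satisfies $\osc_{P_r}\partial u\leq Cr^\alpha$ for $r\leq1$.
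\end{thm}
\begin{proof}
Take $\delta_0\leq\eta$, and suppose first that $|\{w\leq1-\eta\}|>\eta$. Let $\psi$ be smooth, convex and non-decreasing, with $\psi=0$ on $[0,2^{-\beta}]$ and $\psi(1)=1$. By Lemma \ref{bochner}, the function $f=1-\psi(w^\beta)\geq0$ satisfies $\cL f\geq-C\delta_0$. This remains true when $\kappa(w)$ is replaced by $\kappa(\max(w,\frac12))$, which makes $\cL$ uniformly parabolic. Also $f\geq\eta$ on a set of measure $\eta$. The weak Harnack inequality of Krylov and Safonov \cite[Chapter VII]{Li} gives, for small $\delta_0$, a constant $\vartheta\in(0,1)$ such that $w\leq1-\vartheta$ on $P_\vartheta$.

Put $\mu_i=(1-\vartheta)^i$ and $r_i=(\vartheta(1-\vartheta)^{(n-2)/2})^i$. Then
\[r_{i+1}^2/\kappa(\mu_{i+1})\leq\vartheta^2r_i^2/\kappa(\mu_i).\]
So we can repeat the argument for the rescalings \eqref{scale} with parameters $(\mu_i,r_i)$, until Lemma \ref{nondeg} applies at some step $j$. Since $\kappa(\mu_i)\leq1$, we get $w\leq\mu_i$ on $P_{r_i}$ for $i\leq j$, and $\osc_{P_r}\partial u\leq C\mu_j(r/r_j)^{1/2}$ for $r\leq r_j$. Choose $\alpha\leq\frac12$ with $\mu_1\leq r_1^\alpha$.
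\end{proof}

\begin{lem}\label{epsreg}
There are $\varepsilon_0,R_0>0$, depending only on $M$ and $N$, with the following property. Let $u$ solve \eqref{app} on $P_R(x_0,t_0)$, where $R\leq R_0$, and let $\int_{B_R(x_0)}w^n\leq\varepsilon_0$ at all times. Then $w\leq C/R$ on $P_{R/2}(x_0,t_0)$, and the parabolic $C^{0,\alpha}$-norms of $u$ and $\nabla u$ on $P_{R/4}(x_0,t_0)$ are at most $C(R)$.
\end{lem}
\begin{proof}
Suppose that $Rw$ is very large at a point of $P_{R/2}(x_0,t_0)$. By moving repeatedly to a nearby point where $w$ is twice as large, we find $z$ and $\mu\geq1$ such that $w(z)=\mu/2$ and $w\leq\mu$ on $P_{1/\mu}(z)\subset P_R(x_0,t_0)$. Since $\kappa(\mu)\geq1$, the rescaling \eqref{scale} with $r=c/\mu$ is a $\delta_0$-solution for some $c=c(M,N)$. By Theorem \ref{holder}, at the time of $z$ we have $w\geq\mu/4$ on a ball of radius $c'/\mu$. This is impossible if $\varepsilon_0$ is small. The H\"older bounds now follow from Theorem \ref{holder} and Lemma \ref{time}.
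\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Projecting mollifications of $u_0$ onto $N$ gives smooth maps that converge to $u_0$ in $W^{1,n}$ \cite{SU}. Let $u_j$ solve \eqref{app} with these data and $\varepsilon_j\to0$. Consider the statement that $u_j$ exists on $[0,T]$ and satisfies $\int_{B_R(x)}w_j^n\leq\varepsilon_0$ there for all $x$. Pass to a subsequence such that, for each rational pair $(T,R)$, this statement holds for all large $j$ or fails for all large $j$. Let $T_1$ be the supremum of those $T$ for which it holds with some $R$. By \eqref{local} and Lemma \ref{epsreg}, $T_1>0$.

Along a subsequence, $u_j\to u$ and $\nabla u_j\to\nabla u$ locally uniformly on $M\times(0,T_1)$. By Schauder theory the convergence is smooth where $\nabla u\neq0$. Since $\sqrt{\rho_j}\,\partial_tu_j$ is bounded in $L^2$, the limit solves \eqref{rflow}. It inherits \eqref{local} and the monotonicity of the energy.

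If $a<1$, then $\partial_tu_j$ is bounded in $L^2$ and the initial value is attained. If $a=1$, then $\kappa=1$ and $w_j\leq Ct^{-1/2}$ for small $t$. Put $r=c\sqrt t$. Lemma \ref{bochner} and the local maximum principle \cite[Chapter VII]{Li} give $\sup_{P_r(x,t)}w_j^n\leq C\fint_{P_{2r}(x,t)}w_j^n$. Lemma \ref{time} and \eqref{scale} give
\[|u_j(x,t)-u_j(x,t-r^2)|\leq Cr\sup_{P_r(x,t)}w_j.\]
Integrating in $x$ and summing a geometric series, we get $\|u_j(t)-u_j(0)\|_{L^n}\leq C\sqrt t$.

Suppose that $T_1<\infty$. By \eqref{local}, the measures $|\nabla u(t)|^ndv$ have a limit as $t\nearrow T_1$. Let $\Sigma_1$ be the set of its atoms of mass at least $\varepsilon_0/2$. Let $x\notin\Sigma_1$. By \eqref{local}, on a small ball about $x$ the energy of $u_j$ stays below $\varepsilon_0$ on a fixed time interval around $T_1$, as long as $u_j$ exists. Therefore $\Sigma_1\neq\emptyset$, by the definition of $T_1$. Also $u(t)\to u(T_1)$ in $C^1_{loc}(M\setminus\Sigma_1)$, and
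\[E_n(u(T_1);M)\leq\lim_{t\nearrow T_1}E_n(u(t);M)-\frac{\varepsilon_0}{2n}\,\#\Sigma_1 .\]

We restart the flow in a way that preserves the estimates across $T_1$. Choose $t_j\nearrow T_1$ so slowly that $u_j(t_j)\to u(T_1)$ in $C^1_{loc}(M\setminus\Sigma_1)$. Let $f_j$ be projected mollifications of $u(T_1)$. Let $\eta_j$ be cut-off functions equal to $1$ near $\Sigma_1$. If their supports shrink to $\Sigma_1$ slowly enough, the projection of $\eta_jf_j+(1-\eta_j)u_j(t_j)$ onto $N$ tends to $u(T_1)$ in $W^{1,n}$. Continue \eqref{app} from this map at time $t_j$.

Away from $\Sigma_1$, the concatenated maps are smooth solutions with small local energy on both sides of $T_1$. So Lemma \ref{epsreg} applies across $T_1$. We now repeat the argument. Each singular point uses up energy at least $\varepsilon_0/2n$, so the process ends after finitely many steps.
\end{proof}

\section{A metric with a spiral valley}

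From now on $a=0$, $n\geq40$, $n'=n/(n-1)$, and $N$ is the round sphere $S^n$.

We first record some facts about \eqref{nflow} with smooth initial data; see also \cite{Hu}. By Lemma \ref{bochner} and the maximum principle, a gradient bound for \eqref{app} persists for a time independent of $\varepsilon$. The construction above therefore gives a regular solution on a maximal interval $[0,T)$. It is continuous in $W^{1,n}$ and has bounded gradient on compact time intervals. It is unique in this class, by Gronwall's inequality and the identity
\[\langle|\nabla u|^nu-|\nabla v|^nv,u-v\rangle=\tfrac12(|\nabla u|^n+|\nabla v|^n)|u-v|^2.\]
It satisfies Lemma \ref{epsreg} with $\varepsilon_0/2$, so $T<\infty$ only if energy concentrates. It also satisfies the integrated form of \eqref{energy} with ``$\leq$'', for $\Phi\geq0$. For almost every $t$, the field $F=|\nabla u|^{n-2}\nabla u$ lies in $W^{1,2}$. Lemma \ref{second} holds at these times, because $u$ is smooth where $F\ne0$ and $\nabla F=0$ almost everywhere else.

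\subsection*{The metric}
Identify $S^n$ with $\R^n\cup\{\infty\}$ by stereographic projection. The round metric is then $\Omega^2dx^2$ with $\Omega=2/(1+|x|^2)$. Let $h\in\{n-2,n-3\}$ be even, and write
\[x=(y,z,x')\in\R^2\times\mathbb C^{h/2}\times\R^{n-2-h},\qquad r=|z| .\]
Let $\mathcal G$ be the compact group generated by $U(h/2)$, the conjugation $z\mapsto\bar z$, and $x'\mapsto-x'$. It acts on the domain and on the target, and its fixed set in $\R^n$ is the plane $\R^2$. In this plane let $\Gamma$ be the unit circle, and let
\[\gamma(s)=(1+1/s)(\cos s,\sin s),\]
with unit normal $\mathbf n(s)$. Successive turns of $\gamma$ are about $2\pi s^{-2}$ apart. So for large $s_*$, the formula $y=\gamma(s)+\nu\,\mathbf n(s)$ defines coordinates on $\{s>s_*,\,|\nu|<s^{-2}\}$, with bounded derivatives of every order. Put
\[\varphi=\psi\,e^{-s}\big(r^2-\nu^2-e^{-2s}\big).\]
Here $\psi$ is a fixed cut-off function of $s-s_*$ and $s^4|x-\gamma(s)|^2$. It is supported where $s>s_*$ and $|x-\gamma(s)|<s^{-2}$, and equals $1$ where $s\geq s_*+1$ and $|x-\gamma(s)|\leq s^{-2}/2$. Each derivative of $\varphi$ is $O(s^Ce^{-s})$. Hence $\varphi$ extends by zero to a smooth function, which tends to $0$ in $C^\infty$ as $s_*\to\infty$.

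Let $B=r^2I-z\otimes z-(h-1)\,iz\otimes iz$ on $\mathbb C^{h/2}=\R^h$, extended by zero to $\R^n$. We fix a large $s_*$ and define
\[g=\Omega^2\exp(\varphi B).\]
This is a smooth $\mathcal G$-invariant metric, as close to the round one as we wish. Since $B$ is trace-free, $dv=\Omega^ndx$.

Let $u$ be $\mathcal G$-equivariant. Its $\mathbb C^{h/2}$-component $u^z$ is fixed by the stabiliser of $z$, so $u^z=f(y,r,x')z/r$ with $f$ real. The other components depend on $z$ only through $r$. Thus $\partial u$ stretches every vector of $\R^h$ orthogonal to $z$ by the factor $|u^z|/r$. On these vectors $B$ has the eigenvalue $r^2$ with multiplicity $h-2$, and the eigenvalue $-(h-2)r^2$ once. Consequently $|\nabla u|^ndv=w^ndx$, where from now on
\begin{equation}\label{w}
\begin{gathered}
w^2=|\partial u|^2+q\,r^{-2}|u^z|^2,\qquad q=Q(\varphi r^2),\\
Q(\xi)=(h-2)e^{-\xi}+e^{(h-2)\xi}-(h-1).
\end{gathered}
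\end{equation}
The function $Q$ is convex and non-negative, and $Q(\xi)=c_h\xi^2+O(\xi^3)$ with $c_h>0$.

Equivariance is preserved by the flow. The functionals $E_n$ and $\frac1n\int w^ndx$ are $\mathcal G$-invariant and agree on equivariant maps. Averaging test fields over $\mathcal G$ shows that their first variations agree at such maps. So an equivariant solution satisfies, in Euclidean terms,
\begin{equation}\label{reduced}
\Omega^n\partial_tu=\partial_j(w^{n-2}\partial_ju)+w^nu-w^{n-2}q\,r^{-2}u^z .
\end{equation}
Let $Z$ be an affine vector field such that, for a constant $c$, the matrix $\partial Z-cI$ is antisymmetric and $Zr=cr$. Let $\zeta$ be a cut-off function. Multiplying \eqref{reduced} by $\zeta\,Zu$, which is allowed when $F\in W^{1,2}$, gives the Pohozaev inequality
\begin{equation}\label{poho}
\Big|\int\zeta\,(Zq)\,w^{n-2}\frac{|u^z|^2}{r^2}\,dx\Big|\leq C\int|Z|\big(\zeta|\partial_tu|w+|\partial\zeta|w^n\big)dx .
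\end{equation}

\subsection*{The reduced energy}
A M\"obius map $\omega:S^n\to S^n$ has a centre $p\in\R^n$ and a scale $\mu>0$, defined by $|\partial\omega|=2\sqrt n\,\mu/(\mu^2+|x-p|^2)$. Put $E_*=\int|\partial\omega|^ndx=nE_n(\mathrm{id};S^n)$. We use the following theorem of Guerra, Lamy and Zemas \cite[Theorem 1.1]{GLZ}. Every $v\in W^{1,n}(S^n,S^n)$ of degree one has $\int|\partial v|^n\geq E_*$, and there is a M\"obius map $\omega$ with
\begin{equation}\label{GLZ}
\int|\partial(v-\omega)|^ndx\leq C(n)\Big(\int|\partial v|^ndx-E_*\Big).
\end{equation}

Use $\mathbf n(s)$ as the $y_2$-direction. As $s\to\infty$, the function $e^{10s}q(\gamma(s)+e^{-s}x)$ tends to $q_*=c_hr^4(r^2-y_2^2-1)^2$ in $C^1_{loc}$. For $\omega$ with centre $(0,b)\in\R^2$ and scale $m$, define
\[\cV(b,m)=\frac12\int q_*|\partial\omega|^ndx .\]

\begin{lem}\label{well}
The function $\cV$ has a non-degenerate local minimum at a point $(0,m_0)$, with value $\cV_0>0$.
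\end{lem}
\begin{proof}
The normalised measure $|\partial\omega|^ndx$ is the law of $(0,b)+m\xi/\sqrt X$, where $\xi$ is a standard Gaussian vector in $\R^n$ and $X$ is an independent $\chi^2_n$ variable. Weighting by $r^4$ gives a factor $cm^4$, and turns $|\xi^z|^2$ and $X$ into $\chi^2_{h+4}$ and $\chi^2_{n-4}$ variables. Therefore
\[\frac{\cV}{cm^4}=\frac{(h+3)^2+2h+10}{(n-6)(n-8)}m^4-\frac{2(h+3)(1+b^2)-4b^2}{n-6}m^2+(1+b^2)^2 .\]
In terms of $\tau=\frac{(h+3)m^2}{(n-6)(1+b^2)}$, this reads
\[\cV=c'(1+b^2)^4\Big(K\tau^4-2\tau^3+\tau^2+\frac{4b^2\tau^3}{(h+3)(1+b^2)}\Big),\]
where $K=\frac{n-6}{n-8}\big(1+\frac{2h+10}{(h+3)^2}\big)$. Since $h+3\geq n\geq40$, we have $1<K\leq\frac{17}{16}\cdot\frac{421}{400}<\frac98$. So $K\tau^4-2\tau^3+\tau^2$ has a positive non-degenerate local minimum at $\tau=(3+\sqrt{9-8K})/4K$. The claim follows.
\end{proof}

Fix a closed disc $\cK$ about $(0,m_0)$ that contains no other critical point of $\cV$, and fix $\sigma\in(0,\frac1{10})$, such that
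\begin{equation}\label{walls}
\cV\geq\cV_0\ \text{ on }\cK,\qquad\cV\geq e^{20\sigma}\cV_0\ \text{ on }\partial\cK .
\end{equation}

\section{Neck estimates}

Let $\bar s$ be large. Let $u$ be an equivariant solution of degree one with $\int w^n\leq E_*+e^{-\bar s}$. We write $o(1)$ for quantities that tend to zero as $\bar s\to\infty$, uniformly in $u$, in $t$ and in the parameter $s_0\geq\bar s$ below. Balls, distances and integrals of $w$ are Euclidean. Norms of $F$ and $\partial_tu$ refer to $g$.

Let $(p(t),\mu(t))$ be the conformal barycentre \cite{DE} of the measure $w^ndx$, regarded as a point of the upper half-space. The barycentre of a non-atomic measure is continuous and M\"obius equivariant. So $(p,\mu)$ is continuous in $t$, and $p\in\R^2$. By \eqref{GLZ},
\begin{equation}\label{close}
\|\partial(u(t)-\omega)\|_{L^n}=o(1)
\end{equation}
for a M\"obius map $\omega$ with centre $p(t)$ and scale $\mu(t)$. When $p$ is near the spiral, define $s(t)$, $b(t)$, $m(t)$ by
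\[p=\gamma(s)+be^{-s}\mathbf n(s),\qquad\mu=me^{-s}.\]
Balls $B_\varrho$ are centred at $p(t)$ unless stated otherwise.

Given $s_0\geq\bar s$, put
\[\lambda=e^{-s_0},\qquad D=\lambda^{10},\qquad r_0=\lambda D^{-1/n},\qquad R=r_0^{1-1/n}.\]
Then $\lambda\ll r_0\ll R\leq\lambda^{2/3}$ and $r_0\leq\lambda^{3/4}$. Let $U$ be the $s_0^{-2}/4$-neighbourhood of $\gamma([s_0-3,s_0+3])$. We use two weights.

The first is a cut-off function $\chi=\chi_{s_0}$. It equals $1$ within distance $10R$ of $\gamma([s_0-1,s_0+1])$, vanishes beyond distance $s_0R$, and is linear in the logarithm of the distance in between. This distance is at least $r$, so
\begin{equation}\label{chi}
|\partial\chi|\leq\frac C{r\log s_0}.
\end{equation}
The second weight is
\[W=W_{s_0}=1+D\exp\big(20/\dist(x,\Gamma)\big).\]
It satisfies
\begin{equation}\label{W}
c\leq DW\leq C\ \text{ on }U,\qquad|\nabla W|\leq C(s_0+\log W)^2W .
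\end{equation}
These properties also hold for $\min(W,j)$ when $j$ is large. All arguments below are carried out for these bounded weights, with constants independent of $j$, and then $j\to\infty$.

In this section we fix a time at which
\begin{gather}
|s-s_0|\leq\sigma,\qquad(b,m)\in\cK,\label{C1}\\
\int\chi w^n\leq E_*+e^{3\sigma}\cV_0D,\qquad\int W(1-\chi)w^n\leq2\Lambda .\label{C2}
\end{gather}
The constant $\Lambda$ is fixed in Section 6, before $\bar s$, and $C$ may depend on it. On $U$ we have
\begin{equation}\label{q}
q\leq C\lambda^2(\lambda+|x-p|)^8,\qquad q/r+|\partial q|\leq C\lambda^2(\lambda+|x-p|)^7 .
\end{equation}
Write $\cE(\varrho)=\int_{B_{2\varrho}\setminus B_\varrho}w^n$.

\begin{lem}\label{structure}
\begin{enumerate}
\item[(i)] There is a M\"obius map $\omega$, with centre $p+o(\lambda)$ and scale $(1+o(1))\mu$, such that $\int_{B_{r_0}}|\partial(u-\omega)|^n\leq CD$.
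\item[(ii)] $\int_{\R^n\setminus B_\varrho}\chi w^n\leq C(\lambda/\varrho)^n$ for $\varrho\leq r_0$, and $\int_{U\setminus B_{r_0}}w^n\leq CD$.
\item[(iii)] $\int_{B_\varrho}(w^n-|\partial u|^n)=e^{-10s}\cV(b,m)+o(D)$ for $r_0\leq\varrho\leq2R$.
\item[(iv)] $\int\chi w^n\geq E_*+e^{-10s}\cV(b,m)-o(D)$.
\end{enumerate}
\end{lem}
\begin{proof}
There are $l$ disjoint dyadic annuli between the radii $r_0$ and $R$, where $1/l=o(1)$. Let $\cE_0$ be the least of their energies. By \eqref{close}, $\cE_0=o(1)$. In the corresponding annulus choose a sphere $\partial B_{\varrho_1}$ with $\varrho_1\int_{\partial B_{\varrho_1}}w^n\leq C\cE_0$. On this sphere $u$ has oscillation at most $C\cE_0^{1/n}$. By inversion, coning and projection, $u|_{B_{\varrho_1}}$ extends to a map $\hat u:S^n\to S^n$ with energy at most $C\cE_0$ outside $B_{\varrho_1}$. It has degree one by \eqref{close}. Hence
\begin{equation}\label{cut}
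E_*\leq\int|\partial\hat u|^n\leq\int_{B_{\varrho_1}}|\partial u|^n+C\cE_0 .
\end{equation}
With \eqref{C2} and \eqref{GLZ} this gives, for some M\"obius map $\omega$,
\[\int_{\R^n\setminus B_{\varrho_1}}\chi w^n+\int|\partial(\hat u-\omega)|^n\leq C(D+\cE_0).\]
By \eqref{close}, $\omega$ has the stated centre and scale. So its energy outside $B_\varrho$ is at most $C(\lambda/\varrho)^n$. Since $(\lambda/r_0)^n=D$, we get $l\cE_0\leq C(D+\cE_0)$, that is, $\cE_0=o(D)$. This proves (i) and the first part of (ii). The second part follows from \eqref{W} and \eqref{C2}.

For $K\geq1$, summing (ii) over dyadic annuli gives
\begin{equation}\label{tail}
\int_{B_{2R}\setminus B_{K\lambda}}\lambda^2|x-p|^8w^n\leq C(K^{8-n}+\lambda^2)D .
\end{equation}
On $B_{K\lambda}$ we expand \eqref{w} and use (i), noting that $\omega$ stretches every vector by $|\partial\omega|/\sqrt n$. This proves (iii). Then (iv) follows from \eqref{cut}.
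\end{proof}

For the rest of this section assume also that $F\in W^{1,2}$ and that
\[\cT=\Big(\int W|\partial_tu|^2dv\Big)^{1/2}\]
is finite. Put $\Theta=1+\sqrt D\,\cT$, so that $\|\partial_tu\|_{L^2(U)}\leq C\Theta$.

Let $\eta\geq0$ be Lipschitz, with $|\nabla\eta|\leq K\eta$ for a function $K\geq1$. With $2^*=2n/(n-2)$, H\"older's inequality gives, on any set,
\begin{equation}\label{interp}
\|K\eta F\|_{2}\leq\|\eta F\|_{2^*}^{1-2/n}\,\|K^{n/2}\eta F\|_{n'}^{2/n}.
\end{equation}
Also $\|\eta|\nabla u|^n\|_2\leq\|\nabla u\|_{L^n(\{\eta>0\})}\|\eta F\|_{2^*}$. So if the energy on $\{\eta>0\}$ is small, Lemma \ref{second} and Sobolev's inequality yield
\begin{equation}\label{W12}
\|\eta F\|_{W^{1,2}}\leq C\|\eta\,\partial_tu\|_2+C\|K^{n/2}\eta F\|_{n'} .
\end{equation}
If $\eta=\zeta^n$ for a cut-off function $\zeta$ at scale $\varrho$, we may take $K^{n/2}\eta\leq C\varrho^{-n/2}$.

\begin{lem}\label{neck}
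For $r_0\leq\varrho\leq s_0^{-2}/10$ we have $\cE(\varrho)\leq C\cM(\varrho)$, where
\[\cM(\varrho)=D(r_0/\varrho)^{n-1/2}+(\Theta\varrho^{n/2})^{n'} .\]
\end{lem}
\begin{proof}
Otherwise there is a sequence, with $\bar s\to\infty$, along which the maximum of $\cE/\cM$ tends to infinity. Let $\varrho$ be a maximum point. Since $\cE\leq CD$, we have $\varrho/r_0\to\infty$ and $\varrho\leq D^{1/n}$. Let $\bar u$ be the mean of $u$ on $B_{2\varrho}\setminus B_\varrho$, and consider the maps
\[\cE(\varrho)^{-1/n}\big(u(p+\varrho x)-\bar u\big).\]
Their energy on $\{\tau<|x|<2\tau\}$ is at most $\max(\tau,1/\tau)^{n-1/2}$. Moreover $\Theta\varrho^{n/2}=o(\cE(\varrho)^{1/n'})$ and $\cE(\varrho)\to0$. By \eqref{W12}, a subsequence converges strongly in $W^{1,n}_{loc}(\R^n\setminus\{0\})$ to a non-constant map $v$. It solves $\dv F_v=0$, where $F_v=|\partial v|^{n-2}\partial v$.

Let $\zeta$ be a cut-off function for $\{|x|\leq1\}$ in $\{|x|<2\}$, and let $c=\lim\bar u\in S^n$. Testing the conservation law $\dv(u\wedge F)=u\wedge\partial_tu$ with $\zeta((x-p)/\varrho)$ gives $c\wedge\int F_v\cdot\partial\zeta=0$. Since $\langle c,\partial v\rangle=0$, it follows that $\int F_v\cdot\partial\zeta=0$.

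Let $\tilde v=(1-\zeta)v$. For $\psi\in C_c^\infty(\R^n,\R^{n+1})$ and any constant $\bar\psi$,
\[\int\langle F_{\tilde v},\partial\psi\rangle=\int\langle F_{\tilde v}-(1-\zeta)F_v,\partial\psi\rangle+\int\langle F_v\cdot\partial\zeta,\psi-\bar\psi\rangle .\]
By Poincar\'e's inequality this is at most $C\|\partial\psi\|_n$. Let $f_\tau$ solve the $n$-Laplace system on $\{|x|<\tau\}$ with the boundary values of $\tilde v$. By monotonicity, $\|\partial(\tilde v-f_\tau)\|_n\leq C$. Uhlenbeck's gradient bound \cite{U} gives
\[\sup_{|x|<\tau/2}|\partial f_\tau|^n\leq C\tau^{-n}\int_{|x|<\tau}|\partial f_\tau|^n\leq C\tau^{-1/2}.\]
Letting $\tau\to\infty$, we see that $v$ has finite energy near infinity. By inversion it also has finite energy near $0$. Points have zero $n$-capacity, so $v$ solves the $n$-Laplace system on all of $S^n$. Hence $v$ is constant, which is a contradiction.
\end{proof}

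Lemmas \ref{structure} and \ref{neck} imply $\cE(\varrho)\leq C(R/\varrho)^n\cM(R)$ for all $\varrho\leq R$. Summing over dyadic annuli gives $\|w\|_{L^2(B_{2R})}\leq C\cM(R)^{1/n}R^{n/2-1}$. From now on let $\zeta$ be a radial cut-off function for $B_R$ in $B_{2R}$. Then \eqref{poho} becomes
\begin{equation}\label{force}
\Big|\int\zeta\,(Zq)\,w^{n-2}\frac{|u^z|^2}{r^2}\Big|\leq C\,\frac{\cM(R)}R\,\sup_{B_{2R}}|Z| .
\end{equation}

The next lemma shows that the bubble cannot rest in the valley, and that the energy flux across our weights is small compared with the dissipation.

\begin{lem}\label{flux}
We have $\cT^2\geq1/D$ and $\cM(R)\leq2(\Theta R^{n/2})^{n'}$. Moreover
\begin{gather}
\int_{U\setminus B_{2R}}r^{-2}w^{2n-2}\leq CD\cT^2,\label{hardy}\\
\int\big((1-\chi)|\nabla W|+D^{-1}|\nabla\chi|\big)|F||\partial_tu|\,dv=o(\cT^2).\label{smallflux}
\end{gather}
\end{lem}
\begin{proof}
Let $x_0=\gamma(s(t))$. Let $O$ be the infinitesimal rotation of the $y$-plane with $O\mathbf n=\mathbf n'$ at $s(t)$, and put
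\[Z=\gamma'(s(t))+(O-I)(x-x_0).\]
The coordinate functions $r,\nu,s$ satisfy
\[Zr=-r,\qquad|Z\nu+\nu|\leq C|x-x_0|^2,\qquad|Zs-1|\leq C|x-x_0|.\]
The function $\xi=\varphi r^2$ is a homogeneous polynomial of degree five in $(r,\nu,e^{-s})$. So $|Z\xi+5\xi|\leq C\lambda(\lambda+|x-p|)^5$ on $B_{2R}$. Since $\xi Q'(\xi)\geq Q(\xi)$,
\[Zq\leq-5q+C\lambda^2(\lambda+|x-p|)^9 .\]
By Lemma \ref{structure}, the left-hand side of \eqref{force} is therefore at least $cD$. Thus $\cM(R)\geq cDR$. The first term of $\cM(R)$ is $Dr_0^{1-1/(2n)}=o(DR)$, so the second term dominates. It follows that
\[\Theta\geq cDR^{1-n/2}\geq c\lambda^{10-38/3}\geq2.\]
This proves the first two claims, and it shows that $\Theta\leq2\sqrt D\,\cT$.

Apply \eqref{W12} with $\eta=\sqrt W(1-\zeta)^n$. The annulus $B_{2R}\setminus B_R$ contributes at most
\[CD^{-1/2}R^{-n/2}\cE(R)^{1/n'}\leq C\cT\]
to $\|K^{n/2}\eta F\|_{n'}$. Outside $B_{2R}$ take $K=1+|\nabla W|/W$. There $(K^{n/2}\eta)^{n'}\leq s_0^CW$, by \eqref{W} and $n'<2$. Also $\int_{\R^n\setminus B_{2R}}Ww^n\leq C$. So this region contributes at most $s_0^C=o(\cT)$. Hence $\|\eta F\|_{W^{1,2}}\leq C\cT$.

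Hardy's inequality in the variable $z\in\R^h$ now gives \eqref{hardy}. By \eqref{interp}, the $L^2$-norm of $K\eta F$ outside $B_{2R}$ is $o(\cT)$. The integrand in \eqref{smallflux} vanishes on $B_{2R}$. So \eqref{smallflux} follows from these two bounds, \eqref{chi} and the Cauchy--Schwarz inequality.
\end{proof}

We also need the non-degeneracy of the M\"obius maps, in the following form.

\begin{lem}\label{rigid}
Let $v_j\to\mathrm{id}$ in $W^{1,n}\cap C^0$, as maps of the round sphere, and let $0<D_j\to0$. Suppose that, uniformly for $\psi\in W^{1,n}\cap L^\infty(S^n,\R^{n+1})$,
\[\Big|\int|\nabla v_j|^{n-2}\langle\nabla v_j,\nabla\psi\rangle-|\nabla v_j|^n\langle v_j,\psi\rangle\Big|\leq CD_j\|\psi\|_\infty+o(D_j^{1/n'})\|\nabla\psi\|_n .\]
Then $\int|\nabla v_j|^n=E_*+o(D_j)$.
\end{lem}
\begin{proof}
Let $\omega_j\to\mathrm{id}$ be a M\"obius map nearest to $v_j$ in $L^2$. By conformal invariance we may replace $v_j$ by $v_j\circ\omega_j^{-1}=\mathrm{id}+X_j$. Minimality gives $\int\langle X_j,Z\rangle=o(\|X_j\|_2)$ for each conformal vector field $Z$.

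Subtract the equation of the identity map and test with $X_j$. We have $\langle v_j,X_j\rangle=-\langle\mathrm{id},X_j\rangle=\frac12|X_j|^2$ and $\|X_j\|_\infty\to0$. So monotonicity gives
\[\int\big(|\nabla X_j|^2+|\nabla X_j|^n\big)\leq C\|X_j\|_2^2+o(D_j).\]
By Taylor's formula, $\int|\nabla v_j|^n-E_*$ is at most a constant times the left-hand side. It thus suffices to show that $\|X_j\|_2^2=o(D_j)$.

If this fails, a subsequence of $X_j/\|X_j\|_2$ converges weakly in $W^{1,2}$ to a tangent field $Y$ with $\|Y\|_2=1$. This field is orthogonal to the conformal fields and solves the linearised equation. Testing that equation with $Y$, regarded as a map into $\R^{n+1}$, gives
\[0=\int|\nabla Y|^2+\frac{n-2}n(\dv Y)^2-n|Y|^2=\frac12\int\Big|L_Yg_{S^n}-\frac2n(\dv Y)g_{S^n}\Big|^2 .\]
So $Y$ is conformal, which is a contradiction.
\end{proof}

Let $\cN\subset U$ be the $2s_0R$-neighbourhood of $\gamma([s_0-2,s_0+2])$.

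\begin{lem}\label{good}
Suppose in addition that $\Theta\leq CD^{1/n'}r_0^{1-n/2}$. Then $(b,m)=(0,m_0)+o(1)$, and
\[\int_{B_{2R}}w^n\leq E_*+e^{-10s}\cV_0+o(D),\qquad\int_{\cN\setminus B_{2R}}w^n=o(D).\]
\end{lem}
\begin{proof}
Since $r_0^{1/2}\leq\lambda^{3/8}$ and $D^{1/n}\geq\lambda^{1/4}$, Lemma \ref{flux} gives
\begin{equation}\label{MR}
\cM(R)^{1/n'}\leq2\Theta R^{n/2}\leq CD^{1/n'}r_0^{1/2}=o(D).
\end{equation}
Use \eqref{force} with $Z=x-p$ and with the constant field $Z=\lambda\,\mathbf n(s(t))$. By \eqref{q}, \eqref{tail} and Lemma \ref{structure}(i), we obtain $\partial_m\cV(b,m)=o(1)$ and $\partial_b\cV(b,m)=o(1)$. This proves the first claim.

As in Lemma \ref{structure}, cut $u$ along a sphere in $B_{4R}\setminus B_{2R}$. The resulting map $\hat u$ has energy at most $C\cM(R)$ outside $B_R$. We apply Lemma \ref{rigid} to $\hat u\circ\omega^{-1}$, along any sequence with $\bar s\to\infty$. Convergence to the identity in $W^{1,n}$ follows from \eqref{close}.

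For uniform convergence, use \eqref{W12} and the Sobolev and Morrey inequalities. On balls of radius $c\lambda$ they show that the maps $u(p+\lambda\,\cdot)$ are locally equicontinuous. On dyadic annuli they give
\[\osc_{B_{2\varrho}\setminus B_\varrho}u\leq C\big(\lambda/\varrho+\cM(\varrho)^{1/n}\big),\qquad C\lambda\leq\varrho\leq4R .\]
Summing, we see that $\hat u$ has oscillation at most $C/K+o(1)$ outside $B_{K\lambda}$.

For the approximate equation, split a test map as $\zeta\psi+(1-\zeta)\psi$. The second part contributes at most $C\cM(R)^{1/n'}(\|\psi\|_\infty+\|\partial\psi\|_n)$. By \eqref{reduced}, the first part contributes at most
\[C\int_{B_{2R}}\Big(\big(|\partial_tu|+qw^n+\frac qrw^{n-1}\big)|\psi|+qw^{n-1}|\partial(\zeta\psi)|\Big).\]
By \eqref{MR}, \eqref{q} and Lemma \ref{structure}(ii), the coefficient of $|\psi|$ has integral at most $CD$. Also $\int_{B_{2R}}q^{n'}w^n=o(D)$. So Lemma \ref{rigid} applies and gives $\int_{B_{2R}}|\partial u|^n\leq E_*+o(D)$. The second claim now follows from Lemma \ref{structure}(iii).

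Finally, $r\leq2s_0R$ on $\cN$, and $|\cN|\leq C(s_0R)^{n-1}$. By H\"older's inequality and \eqref{hardy},
\[\Big(\int_{\cN\setminus B_{2R}}w^n\Big)^{2/n'}\leq C(s_0R)^{n-1+2/n}\Theta^2\leq Cs_0^n\,r_0^{3/n-2/n^2}D^{2/n'} .\]
This proves the last claim.
\end{proof}

\section{Blow-up along a circle}

Let $W_*=\sup_UW$. By \eqref{W}, $e^\sigma\cV_0DW_*\leq C_1$, where $C_1$ is independent of $s_0$ and $\Lambda$. Fix $\Lambda>C_1$ such that
\begin{equation}\label{Lambda}
E_*+2+e^{-5\sigma}(\Lambda+C_1)\leq\Lambda .
\end{equation}
We say that $u(t_0)$ is \emph{prepared at $s_0$} if $s(t_0)=s_0$, the point $(b,m)(t_0)$ lies in the interior of $\cK$, and at time $t_0$
\[\int\chi_{s_0}w^n\leq E_*+e^\sigma\cV_0e^{-10s_0},\qquad\int W_{s_0}(1-\chi_{s_0})w^n\leq\Lambda .\]

\begin{lem}\label{step}
Let $\bar s$ be sufficiently large, and let $u(t_0)$ be prepared at $s_0\geq\bar s$. Then the solution exists up to a time $t_1\in(t_0,t_0+CD]$ at which it is prepared at some $s_1\in[s_0+\sigma/2,s_0+\sigma]$. Conditions \eqref{C1} and \eqref{C2} hold on $[t_0,t_1]$.
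\end{lem}
\begin{proof}
{\bf Step 1.} The bubble stays in the valley and advances.

Consider an interval $[t_0,t]$ on which \eqref{C1} and \eqref{C2} hold. Use \eqref{energy} with $\Phi=W(1-\chi)+W_*\chi\geq W$. By \eqref{smallflux}, the right-hand side is absorbed by the dissipation. So at time $t$,
\[\int W(1-\chi)w^n+W_*\Big(\int\chi w^n-E_*\Big)+\int_{t_0}^t\cT^2\,dt\leq\Lambda+C_1 .\]
The middle term is non-negative by Lemma \ref{structure}(iv). Hence
\begin{equation}\label{budget}
\int W(1-\chi)w^n+\int_{t_0}^t\cT^2\,dt\leq\Lambda+C_1<2\Lambda .
\end{equation}
Next use \eqref{energy} with $\Phi=\chi$. By \eqref{smallflux} and \eqref{budget},
\[\int\chi w^n\leq E_*+e^\sigma\cV_0D+o(D).\]
Both inequalities in \eqref{C2} are thus strictly improved. By continuity they hold as long as \eqref{C1} does.

During this time no energy concentrates, by \eqref{close}, so the solution continues to exist. Since $\cT^2\geq1/D$, \eqref{budget} shows that the boundary of the region \eqref{C1} is reached at a first time $t^*\leq t_0+CD$. Lemma \ref{structure}(iv) and \eqref{C2} give
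\[e^{-10(s-s_0)}\cV(b,m)\leq e^{4\sigma}\cV_0\quad\text{on }[t_0,t^*].\]
By \eqref{walls}, this excludes both $s=s_0-\sigma$ and $(b,m)\in\partial\cK$. Therefore $s(t^*)=s_0+\sigma$.

\medskip\noindent{\bf Step 2.} There is a time at which the tension is small.

Let $t'<t^*$ be the last time with $s(t')=s_0+\sigma/2$. As $p$ is continuous, there are times $t'=\tau_0<\dots<\tau_l\leq t^*$ with $l\geq c/r_0$ and $|p(\tau_{i+1})-p(\tau_i)|=2r_0$. Let $K$ be a large constant, and let $B'$ be the ball of radius $r_0/K$ about $p(\tau_i)$. Write $[v]=\inf_{c}(\fint_{B'}|v-c|^2)^{1/2}$.

The M\"obius map of Lemma \ref{structure}(i) at time $\tau_i$ satisfies $[\omega]\geq cK\lambda/r_0=cKD^{1/n}$. The ball $B'$ is disjoint from $B_{r_0}(p(\tau_{i+1}))$. So Poincar\'e's inequality and Lemma \ref{structure}(i),(ii) give
\[[u(\tau_i)]\geq(cK-C)D^{1/n},\qquad[u(\tau_{i+1})]\leq CD^{1/n}.\]
Fixing $K$, we get $\|u(\tau_{i+1})-u(\tau_i)\|_{L^2(U)}\geq cD^{1/n}r_0^{n/2}$. Summing over $i$ and using \eqref{budget}, we obtain
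\[\int_{t'}^{t^*}\Theta\,dt\geq cD^{1/n}r_0^{n/2-1},\qquad\int_{t'}^{t^*}\Theta^2\,dt\leq CD .\]
Hence Lemma \ref{good} applies at some time $t_1\in(t',t^*)$. Put $s_1=s(t_1)$.

\medskip\noindent{\bf Step 3.} The map $u(t_1)$ is prepared at $s_1$.

Both $\chi_{s_0}$ and $\chi_{s_1}$ are supported in $\cN$ and equal $1$ on $B_{2R}$. By Lemma \ref{good}, $(b,m)$ is interior to $\cK$, and
\[\int\chi_{s_1}w^n\leq E_*+(\cV_0+o(1))e^{-10s_1}.\]
Moreover $W_{s_1}\leq1+e^{-5\sigma}W_{s_0}$. By Lemma \ref{good}, \eqref{budget} and \eqref{Lambda},
\begin{align*}
\int W_{s_1}(1-\chi_{s_1})w^n&\leq\int_{\R^n\setminus\cN}(1+e^{-5\sigma}W_{s_0})w^n+\frac CD\int_{\cN\setminus B_{2R}}w^n\\
&\leq E_*+1+e^{-5\sigma}(\Lambda+C_1)+o(1)\leq\Lambda .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Take $s_0=\bar s$ large and $p=\gamma(s_0)$. In stereographic coordinates on the target, define
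\[u_0(x)=\frac{x-p}{m_0\lambda\,\zeta(x)},\]
with the value $\infty$ where $\zeta=0$. This map is smooth, equivariant and of degree one. It is a M\"obius map on $B_R$ and is constant outside $B_{2R}$. Its energy in between is $O((\lambda/R)^n)=o(D)$. Hence $\int w^n=E_*+(\cV_0+o(1))D$. Its barycentre has $s=s_0+o(\lambda)$ and $(b,m)=(0,m_0)+o(1)$. After changing $s_0$ and $\bar s$ by $o(\lambda)$, the map $u_0$ is prepared at $s_0$.

Apply Lemma \ref{step} repeatedly. We obtain increasing times $t_j$ and parameters $s_j\geq s_0+j\sigma/2$ such that $t_{j+1}-t_j\leq Ce^{-10s_j}$. So $T=\lim t_j$ is finite, and the solution is regular before $T$. The function $s(t)$ is continuous and tends to infinity as $t\nearrow T$, and
\[|p(t)-\gamma(s(t))|+\mu(t)\leq Ce^{-s(t)}.\]
Therefore the set of limit points of $p(t)$ is exactly $\Gamma$. By Lemma \ref{structure}(i), at every point of $\Gamma$ the measures $|\nabla u(t)|^ndv$ concentrate mass at least $E_*$ along a sequence of times tending to $T$. By \eqref{close}, every other point has a neighbourhood on which the energy is below $\varepsilon_0/2$ for all $t$ near $T$. By Lemma \ref{epsreg}, the solution is regular there up to time $T$.
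\end{proof}

\end{document}
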